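\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Three-dimensional quasi-Einstein manifolds]{Classification of compact three-dimensional\\ $m$-quasi-Einstein manifolds for large $m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the compact three-dimensional $m$-quasi-Einstein manifolds, with or without boundary, for every sufficiently large real $m$. No assumption is made on curvature, symmetry, volume or topology. The nontrivial ones are the hemisphere, the cylinder and two $\mathbb{Z}_2$-quotients of the cylinder. Thus the quasi-Einstein analogue of the cosmic no-hair conjecture, which fails for $m=2,\dots,9$, holds for large $m$. It also follows that, in high dimensions, closed Einstein warped products with three-dimensional base are Riemannian products, and $SO(N-2)$-invariant Einstein metrics on $\Sp^N$ are round.
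\end{abstract}

\maketitle

\section{Introduction}

Let $0<m<\infty$. In the terminology of \cite{CSW,HPW1,HPW2}, a connected complete Riemannian manifold $(M^n,g)$, whose boundary may be empty, is $m$-{\it quasi-Einstein} if there are a smooth function $u$ and a constant $\lambda$ such that
\begin{equation}\label{def}
\begin{cases}
\nabla^2u=\dfrac um(Ric-\lambda g)&\text{in } M,\\
u>0&\text{in the interior } M^\circ,\\
u=0&\text{on }\partial M.
\end{cases}
\end{equation}
It is {\it trivial} if $u$ is constant. For integers $m\ge 2$, these manifolds are the bases of Einstein warped products with $m$-dimensional fiber \cite{Besse,KK}. The family interpolates between static spaces, which occur at $m=1$, and gradient Ricci solitons, which correspond to $m=\infty$.

This article concerns the compact three-dimensional case. There are two basic examples, both written with $\lambda=1$.

\begin{example}\label{ex1}
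The round hemisphere $\Sp^3_+$ of radius $\sqrt{m+2}$, with $u=\cos(r/\sqrt{m+2})$, where $r$ is the distance to the pole.
\end{example}

\begin{example}\label{ex2}
The cylinder $[-\frac\pi2\sqrt m,\frac\pi2\sqrt m]\times\Sp^2$, with $g=dr^2+g_{\Sp^2}$ and $u=\cos(r/\sqrt m)$. The structure descends to the quotient by either of the involutions $(r,x)\mapsto(\pm r,-x)$.
\end{example}

The cosmic no-hair conjecture of Boucher, Gibbons and Horowitz \cite{BGH} predicts that the hemisphere is the only compact simply connected three-dimensional static space with connected boundary. Di\'ogenes and Gadelha \cite{DG} asked the corresponding question for quasi-Einstein manifolds. For $m>1$, Di\'ogenes, Gadelha and Ribeiro \cite{DGR} proved that the hemisphere has the largest boundary area, $4\pi(m+2)/\lambda$, among the compact oriented three-dimensional solutions with connected boundary. The known classification theorems require curvature hypotheses. Constant scalar curvature was treated by He, Petersen and Wylie \cite{HPW2} in dimension three, by Costa, Ribeiro and Zhou \cite{CRZ} in dimensions three and four, and by Hor\'acio \cite{Hor} in dimension five. The locally conformally flat case is described in \cite{CMMR,HPW1}.

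Without such hypotheses, uniqueness fails for small $m$. For each $m=2,\dots,6$, B\"ohm \cite{Bohm} found infinitely many $SO(3)\times SO(m+1)$-invariant Einstein metrics on $\Sp^{m+3}$ and on $\Sp^3\times\Sp^m$. Their quotients by $SO(m+1)$ are nontrivial $m$-quasi-Einstein metrics on the $3$-ball and on $\Sp^3$. Non-round examples on the ball also exist for $m=7,8,9$, by work of Nienhaus and Wink \cite{NW}, Wang \cite{Wang}, and Buttsworth and Hodgkinson \cite{BH}, respectively. The numerical experiments in \cite{Wang} suggest that such doubly warped metrics cease to exist in high dimensions.

Our main result shows that for large $m$ there are no nonstandard solutions, symmetric or not.

\begin{theorem}\label{thmA}
There is a constant $m_0$ with the following property. Let $(M^3,g,u,\lambda)$ be a nontrivial compact $m$-quasi-Einstein manifold, with possibly empty or disconnected boundary, where $m\ge m_0$ is any real number. Then, after multiplying $g$ and $u$ by positive constants, it is the hemisphere of Example \ref{ex1}, the cylinder of Example \ref{ex2}, or one of the two $\mathbb Z_2$-quotients of that cylinder. In particular, $\partial M\neq\emptyset$.
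\end{theorem}

This is the analogue for finite $m$ of the classification of three-dimensional shrinking Ricci solitons \cite{Ivey,Per,NiW,CCZ}. It immediately answers the no-hair question for large $m$.

\begin{corollary}\label{corA}
For $m\ge m_0$, a compact simply connected three-dimensional $m$-quasi-Einstein manifold with nonempty connected boundary is homothetic to the hemisphere.
\end{corollary}

Theorem \ref{thmA} also gives uniqueness results for Einstein metrics. The first one below concerns Besse's question \cite{Besse} on the existence of compact Einstein warped products. The second concerns actions of cohomogeneity three.

\begin{corollary}\label{corB}
Let $m\ge m_0$ be an integer and let $E^{m+3}$ be a closed connected Einstein manifold.
\begin{enumerate}
\item If $E$ is a warped product with three-dimensional base, then the warping function is constant.
\item Suppose that $E$ is simply connected and admits a nontrivial isometric action of $SO(m+1)$ whose orbits are points or spheres $SO(m+1)/SO(m)$. Then $E$ is a round $\Sp^{m+3}$, or a product of round spheres $\Sp^2\times\Sp^{m+1}$ or $\Sp^3\times\Sp^m$.
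\end{enumerate}
In particular, for $N\ge m_0+3$, every Einstein metric on $\Sp^N$ invariant under the standard action of $SO(N-2)$ is round.
\end{corollary}

The first step towards Theorem \ref{thmA} is a compactness theorem. Case \cite{Case2} proved precompactness, with varying $m$, for closed quasi-Einstein manifolds under a priori bounds that include noncollapsing. In dimension three we need no such bounds, and we allow a boundary.

\begin{theorem}\label{thmB}
Let $(M^3_\nu,g_\nu,u_\nu)$ be nontrivial, compact, simply connected $m_\nu$-quasi-Einstein manifolds with $\lambda=1$ and $m_\nu\to\infty$. Let $p_\nu$ be a maximum point of $u_\nu$, and put $f_\nu=-m_\nu\log u_\nu$. After adding constants to $f_\nu$, a subsequence of $(M_\nu,g_\nu,f_\nu,p_\nu)$ converges in the pointed smooth sense to one of the standard shrinking solitons $\R^3$, $\Sp^3$ or $\Sp^2\times\R$.
\end{theorem}

Compactness does not suffice for Theorem \ref{thmA}. It says nothing about the region far from $p_\nu$, which contains the boundary. Moreover, the cylinder is degenerate, and a second branch of solutions converges to it as $m\to\infty$:
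\begin{equation}\label{cone}
g=dr^2+\frac{m+2}{m+1}\cos^2\!\Big(\frac r{\sqrt{m+2}}\Big)g_{\Sp^2},\qquad u=\cos\Big(\frac r{\sqrt{m+2}}\Big).
\end{equation}
These solutions have two conical singularities, and we must exclude smooth solutions arbitrarily close to them.

We control the distant region by a weighted maximum principle for $\nabla Ric$, combined with Brendle's uniqueness theorem for the Bryant soliton \cite{Brendle}. An integral identity then shows that a solution which is close to the cylinder, but not locally symmetric, has scalar curvature $2+2/m+o(1/m)$ at the maximum point of $u$. This step is inspired by the rigidity of cylinders among shrinking solitons \cite{CM,LW}, and in particular by the second-order obstruction of Colding and Minicozzi. Finally, we use Case's duality \cite{Case1}, by which $u^{-2}g$ is quasi-Einstein with parameter $-(m+1)$. The duality turns \eqref{cone} into a product. Our expansion holds for the dual metric as well, and the two expansions are incompatible.

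\begin{remark}
The proof is by contradiction and gives no value for $m_0$. The examples above show that $m_0>9$. The static case $m=1$ is not addressed here.
\end{remark}

Section \ref{secB} collects the identities we need. Theorem \ref{thmB} is proved in Section \ref{secC}, Theorem \ref{thmA} in Section \ref{secD}, and Corollary \ref{corB} in Section \ref{secE}.

\section{Background}\label{secB}

From now on, $(M^3,g,u,\lambda)$ is nontrivial and compact, and $m\ge20$. In this section and the next, $c$ and $C$ denote positive constants independent of $M$ and $m$.

We use the following known facts. The boundary is totally geodesic and $\nabla u\ne0$ on it \cite[Section 2]{HPW1}. Consequently, shortest curves between interior points are geodesics contained in $M^\circ$. We have $\lambda>0$, and the universal cover of $M$ is compact \cite[Theorem 4.1]{HPW1}. The scalar curvature satisfies
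\begin{equation}\label{Rlow}
R\ge\frac{6\lambda}{m+2};
\end{equation}
see \cite[Proposition 3.6]{CSW} and \cite[Section 5]{HPW1}. Finally, by \cite{KK},
\begin{equation}\label{mu}
\mu=u\Delta u+(m-1)|\nabla u|^2+\lambda u^2
\end{equation}
is constant. Evaluating at a minimum point of $u$ gives $\mu>0$.

We scale $g$ and $u$ so that $\lambda=\mu=1$, and set $\ep=1/m$, $f=-m\log u$ and $\Delta_f=\Delta-\nabla_{\nabla f}$. On $M^\circ$, equations \eqref{def} and \eqref{mu} become
\begin{equation}\label{sys}
Ric+\nabla^2f-\ep\,df\otimes df=g,\qquad \Delta_ff=-\frac{e^{2\ep f}-1}{\ep}.
\end{equation}
Put $F=5+(e^{2\ep f}-1)/\ep$. Then \eqref{sys} gives
\begin{equation}\label{F}
\Delta_ff=5-F,\qquad F=2+R+(1-\ep)|\nabla f|^2.
\end{equation}

\subsection{The dual solution}
We need the following form of Case's duality \cite{Case1}.

\begin{lemma}\label{dual}
The triple
\[
\hat g=u^{-2}g=e^{2\ep f}g,\qquad \hat f=(1+\ep)f,\qquad \hat\ep=-\frac{\ep}{1+\ep}
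\]
also solves \eqref{sys}. Moreover, $\hat F-5=(1+\ep)u^2(F-5)$ and
\begin{equation}\label{Rhat}
\hat R+\frac6{m-1}=\frac{(m+1)(m+2)}{m(m-1)}\,u^2\Big(R-\frac6{m+2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The conformal change formulas read
\begin{align*}
\widehat{Ric}&=Ric-\ep\nabla^2f+\ep^2df\otimes df-(\ep\Delta f+\ep^2|\nabla f|^2)g,\\
\hat\nabla^2f&=\nabla^2f-2\ep\,df\otimes df+\ep|\nabla f|^2g.
\end{align*}
Hence $\widehat{Ric}+\hat\nabla^2\hat f-\hat\ep\,d\hat f\otimes d\hat f=(1-\ep\Delta_ff)g=\hat g$. On functions we have $\hat\Delta_{\hat f}=e^{-2\ep f}\Delta_f$. Together with $\hat\ep\hat f=-\ep f$, this gives the second equation of \eqref{sys} and the formula for $\hat F$. To obtain \eqref{Rhat}, write the second identity of \eqref{F} for both triples and eliminate $|\nabla f|^2$, using $u^2(F-5)=m(1-u^2)$.
\end{proof}

We call $(g,f,\ep)$ the {\it original} solution and $(\hat g,\hat f,\hat\ep)$ the {\it dual} solution. The metric $\hat g$ is complete on $M^\circ$. If $\partial M\ne\emptyset$, it is smoothly conformally compact, and its sectional curvatures tend to $-|\nabla u|^2=-1/(m-1)$ at $\partial M$.

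{\it In the rest of this section, $(g,f,\ep)$ denotes either solution.} By \eqref{Rlow} and \eqref{Rhat}, $R\ge-1$ in both cases. Since $|\ep|\le1/20$, it follows that
\begin{equation}\label{basic}
F\ge1,\qquad |\nabla f|^2\le\tfrac32F,\qquad f\ge-3,\qquad F^3\le Ce^{f/2}.
\end{equation}
For a fixed $M$, the curvature and each of its covariant derivatives are bounded. Moreover, $|\nabla f|=O(u^{-1})$, $e^{-f/2}=O(u^{m/2})$, and the area of $\{u=t\}$ is $O(t^{-2})$ as $t\to0$. Therefore none of the weighted integrations by parts below produces a boundary term.

For instance, \eqref{F} and \eqref{basic} give $\Delta_fe^{f/2}\le\frac18(20-F)e^{f/2}$. Integrating against $e^{-f}$ yields $\int Fe^{-f/2}\le20\int e^{-f/2}$, and so
\begin{equation}\label{moment}
\int_Me^{-f/2}\le2\int_{\{F\le40\}}e^{-f/2}\le C\,Vol(\{F\le40\}).
\end{equation}

\subsection{Curvature identities}
Define
\[
K=\frac R2g-Ric,\qquad s=\tr K=\frac R2,\qquad A=g-Ric,\qquad Z_{ijl}=\nabla_iK_{jl}.
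\]
Then $\div K=0$. We compute in an orthonormal eigenframe $e_1,e_2,e_3$ of $K$, with eigenvalues $k_1,k_2,k_3$. The curvature operator is diagonal in this frame. If $\{i,j,l\}=\{1,2,3\}$, then $k_l$ is the sectional curvature of $e_i\wedge e_j$, and the corresponding eigenvalue of $A$ is $A_l=1-k_i-k_j$. We write $T^\#$ for the adjugate of a symmetric tensor $T$, so that $T^\#_l=T_iT_j$, and set
\[
G=K-K^2-K^\#-\ep A^\#,\qquad D_{ijl}=Z_{ijl}-Z_{jil},\qquad \Theta_{jl}=\frac12\sum_if_i(D_{ijl}+D_{ilj}).
\]
The next identities are versions of those in \cite{HPW1}. We include a proof because $\ep$ may be negative.

\begin{lemma}\label{ident}
With no summation, and for $i\ne j$, we have
\begin{align}
\nabla_is&=f_i\big(s-k_i+\ep(s+k_i-2)\big),\label{ds}\\
D_{ijj}&=f_i\big(k_j+\ep(k_i+k_j-1)\big).\label{cod}
\end{align}
Moreover,
\begin{equation}\label{lap}
\tfrac12\Delta_fK=G+\ep\Theta.
\end{equation}
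\end{lemma}

\begin{proof}
Apply the Ricci identity to $\nabla^2f=(1-s)g+K+\ep\,df\otimes df$. For distinct $i,j,l$ it gives
\[
D_{ijl}=0,\qquad D_{ijj}=\nabla_is-f_ik_l+\ep f_iA_j.
\]
Since $\sum_jD_{ijj}=\nabla_is$, we obtain \eqref{ds}, and then \eqref{cod}. In tensor form, with $Y=(K-g)\nabla f$,
\[
D_{ijl}=(1+\ep)(f_iK_{jl}-f_jK_{il})+\ep(Y_ig_{jl}-Y_jg_{il}).
\]
Take the divergence in $i$. By the Ricci identity and $\div K=0$, the left side becomes $\Delta K$ minus the diagonal tensor with first entry
\begin{equation}\label{e1}
k_3(k_1-k_2)+k_2(k_1-k_3).
\end{equation}
On the right, the terms in which $K$ is differentiated give $\sum_if_i(Z_{ijl}+\ep D_{ilj})$. In the remaining terms we insert $\nabla^2f=A+\ep\,df\otimes df$. They give $\ep\sum_if_iD_{ijl}$ plus the diagonal tensor with first entry
\begin{equation}\label{e2}
(1+\ep)k_1(A_2+A_3)+\ep\big((k_2-1)A_2+(k_3-1)A_3\big).
\end{equation}
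The sum of \eqref{e1} and \eqref{e2} is $2(k_1-k_1^2-k_2k_3-\ep A_2A_3)=2G_1$.
\end{proof}

It will be essential that $Z$ satisfies a differential inequality with no inhomogeneous term.

\begin{lemma}\label{Zeq}
We have $|G|\le C(|\nabla Z|+\sqrt F\,|Z|)$ and
\begin{equation}\label{lapZ}
|\Delta_fZ|\le C(1+|K|+|\ep|F)|Z|+C|\ep|\sqrt F\,|\nabla Z|.
\end{equation}
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{lap}. For the second, differentiate \eqref{lap} and commute derivatives. We have $|Rm|\le C|K|$, $|\nabla Rm|\le C|Z|$ and $|\nabla^2f|\le C(1+|K|+|\ep|F)$. Hence every term is bounded by the right side of \eqref{lapZ}, except possibly the action of $Rm(\nabla f,\cdot)$ on $K$. The nonzero components of that term are $\pm f_ik_l(k_i-k_j)$ with $i,j,l$ distinct.

Put $a=\ep/(1+\ep)$ and $t=1-k_i$. If $k_j=k_l=at$, then $G_i=t(k_i-at)$, so the quadratic polynomial $k_l(k_i-k_j)-aG_i$ vanishes. Therefore, in general,
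\[
|k_l(k_i-k_j)-aG_i|\le C(1+|K|)\big(|k_j-at|+|k_l-at|\big).
\]
By \eqref{cod}, $f_i(k_j-at)=D_{ijj}/(1+\ep)$, and likewise for $l$. Thus
\[
|f_ik_l(k_i-k_j)|\le C(1+|K|)|Z|+C|\ep|\sqrt F\,|G|,
\]
and the estimate for $G$ completes the proof.
\end{proof}

\section{The Proof of Theorem \ref{thmB}}\label{secC}

In this section $(g,f,\ep)$ is the original solution, and $p$ is a minimum point of $f$. By \eqref{F}, $F(p)\le5$. Since $\nabla F=2(1+\ep(F-5))\nabla f$, we have
\begin{equation}\label{dF}
|\nabla\sqrt F|\le C(1+\ep F),\qquad |\nabla F^{-1/2}|\le C(F^{-1}+\ep).
\end{equation}
The first inequality shows that, for each $\rho$ and all sufficiently large $m$, the ball $B(p,\rho)$ lies in $M^\circ$ and $F\le C(1+\rho)^2$ on it.

\begin{lemma}\label{curv}
For every $k\ge0$ we have $|\nabla^kRm|\le C_kF^{1+k/2}$ and $|\nabla^{k+1}f|\le C_kF^{(k+1)/2}$. Moreover, $d(p,x)\le C\sqrt{F(x)}$ for all $x\in M^\circ$.
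\end{lemma}

\begin{proof}
By \eqref{dF}, $F^{-1/2}$ is uniformly Lipschitz, and it tends to zero at $\partial M$. So $B(x,cF(x)^{-1/2})\subset M^\circ$, and $F\le4F(x)$ on this ball. Let $\Lambda=\max\{1,\sup|Rm|/F\}$. In the metric $\Lambda F(x)g$, the ball of radius $c$ about $x$ has $|Rm|\le4$ and $|\nabla f|^2\le6/\Lambda$.

Pull this metric back by $\exp_x$. On a smaller ball of fixed radius there are harmonic coordinates with uniform $C^{1,\alpha}$ control. The two rescaled equations \eqref{sys} are elliptic equations for the metric and for $f-f(x)$, respectively, with uniformly controlled nonlinearities. Applying Schauder estimates to them alternately bounds all derivatives of both.

Suppose that $\Lambda\to\infty$ along a sequence of solutions, and choose $x$ where $|Rm|/F$ is maximal. In a limit, $f-f(x)$ vanishes, the metric is Ricci-flat, and $|Rm|=1$ at the origin. This is impossible in dimension three. So $\Lambda\le C$, and the derivative estimates follow.

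For the last claim we argue as in \cite{CZ}. Let $\gamma$ be a minimizing geodesic from $p$ to $x$, whose length $L$ we may assume to be large. In the second variation formula, use the piecewise linear cutoff that equals one except on end segments of lengths $cF(p)^{-1/2}$ and $cF(x)^{-1/2}$. With the curvature bound on these segments, it gives $\int_\gamma Ric(\gamma',\gamma')\le C\sqrt{F(x)}$. Since $Ric+\nabla^2f\ge g$, we get $L\le C\sqrt{F(x)}+|\nabla f|(x)\le C\sqrt{F(x)}$.
\end{proof}

Next we prove a noncollapsing estimate. As in \cite{Case2}, it comes from a sharp Sobolev inequality. To reach arbitrarily small scales, we apply that inequality on a space with one more dimension.

\begin{lemma}\label{noncoll}
If $0<\rho\le u(x)/2$ and $|Rm|\le\rho^{-2}$ on $B(x,\rho)$, then
\[
Vol(B(x,\rho))\ge c\rho^3\int_Me^{-f}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=m-1$ and $N=\sigma+4$, and consider
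\[
X=M^\circ\times(0,\pi),\qquad g_X=g+\sigma u^2d\theta^2,\qquad U=u\sin\theta .
\]
Let $\beta=(\sigma^{-1}-|\nabla u|^2)/u^2$. By \eqref{mu} and the trace of \eqref{def}, $\sigma\beta=1+(R-3)/m>0$. In particular, $|\nabla u|^2\le1/\sigma$. The warped product formulas give
\begin{equation}\label{X}
Ric_X-\sigma\frac{\nabla^2_XU}{U}=g_X,\qquad \frac{\Delta_XU}U=(\sigma-1)\beta-1,\qquad \frac{|\nabla U|^2}{U^2}=\frac1{\sigma U^2}-\beta .
\end{equation}
Thus $X$, with the measure $U^\sigma dV_X$, satisfies the curvature-dimension condition $CD(1,N)$.

We claim that any two points $(x_1,\theta_1)$ and $(x_2,\theta_2)$ are joined by a minimizing geodesic in $X$. This is clear if $\theta_1=\theta_2$, so let $\theta_1<\theta_2$. It suffices to consider curves with $\theta\in[\theta_1,\theta_2]$. A shortest one exists in the compact space obtained from $M\times[\theta_1,\theta_2]$ by collapsing the intervals over $\partial M$. Suppose that it passes through some $y\in\partial M$. Then the curve formed by minimizing geodesics from $x_1$ to $y$ in the slice $\theta=\theta_1$, and from $y$ to $x_2$ in the slice $\theta=\theta_2$, is also shortest. Both geodesics are transverse to the totally geodesic boundary. Since $\sqrt\sigma|\nabla u|=1$ on $\partial M$, the blow-up of the metric at $y$ is a Euclidean wedge of angle $\theta_2-\theta_1<\pi$. So the curve has a corner at $y$ and can be shortened. This proves the claim.

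Let $V=\int_XU^\sigma$, $q=\frac{2N}{N-2}$ and $S=\frac{N(N-2)}{4(N-1)}$. The sharp Sobolev inequality under $CD(1,N)$ \cite{BGL,CavM} states that
\begin{equation}\label{sob}
S\,V^{2/N}\Big(\int_X|w|^qU^\sigma\Big)^{2/q}\le\int_X\big(|\nabla w|^2+Sw^2\big)U^\sigma
\end{equation}
for compactly supported Lipschitz functions $w$. Completeness is not needed here. Indeed, by the claim, Klartag's needle decomposition \cite[Theorem 1.2]{Kl} applies to $|w|^q$ minus its mean, and reduces \eqref{sob} to the one-dimensional case.

Write $w=U^{-\sigma/2}\varphi$, where $\varphi$ is supported in a domain $\Omega$. By \eqref{X},
\[
\frac{\Delta_XU^{\sigma/2}}{U^{\sigma/2}}=\frac{\sigma-2}{4U^2}-\frac\sigma4+\frac{\sigma(R-3)}{4m}.
\]
We have $\sigma\le4S\le\sigma+3$ and $R>0$. After an integration by parts, the right side of \eqref{sob} is therefore at most
\[
\int_X|\nabla\varphi|^2+\frac14\Big(\frac{\sigma}{U^2}+R+3\Big)\varphi^2 .
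\]
By H\"older's inequality, $\int U^{-2}\varphi^2\le(\int|w|^qU^\sigma)^{2/q}(\int_\Omega U^{-4})^{2/N}$. Hence
\begin{equation}\label{FK}
\Big(\frac{V}{\int_\Omega U^{-4}}\Big)^{2/N}\le1+\frac1\sigma\cdot\frac{\int_X4|\nabla\varphi|^2+(R+3)\varphi^2}{\int_XU^{-2}\varphi^2}.
\end{equation}

Choose $\theta_0\in(0,\pi/6]$ with $u(x)\sin\theta_0=\rho$, and take
\[
\Omega=B(x,\rho)\times\Big(\theta_0,\ \theta_0+\frac{\rho}{\sqrt\sigma\,u(x)}\Big).
\]
On $\Omega$ we have $\rho/2\le U\le4\rho$, and $g_X$ is uniformly equivalent to the product metric of $B(x,\rho)\times(0,\rho)$. Also $\rho\le1$, because $f\ge-3$. Let $\varphi$ be a product of standard cutoffs with $|\nabla\varphi|\le C/\rho$. By the Bishop--Gromov theorem on $B(x,\rho)$, the right side of \eqref{FK} is at most $1+C/\sigma$. Thus
\[
V\le C\int_\Omega U^{-4}\le C\rho^{-3}Vol(B(x,\rho)).
\]
Finally, $V=\sqrt\sigma\int_0^\pi\sin^\sigma\theta\,d\theta\int_Me^{-f}\ge c\int_Me^{-f}$.
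\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmB}}

\begin{proof}
Normalize so that $\mu=1$, and omit the index $\nu$. The main point is to bound the injectivity radius at $p$ from below along a subsequence.

Consider points at bounded distance from $p$. By Lemma \ref{curv}, the pull-backs of $(g,f)$ by the exponential maps at these points subconverge smoothly on a ball whose radius depends only on the distance bound. We call the result a {\it local limit}. It satisfies $Ric+\nabla^2f=g$, so it is real analytic, and Lemma \ref{ident} holds on it with $\ep=0$.

We first use an integral form of Hamilton's pinching identity \cite{Ham}; compare \cite{NiW}. Set
\[
H=|K|^2\tr(K^2+K^\#)-s\langle K,K^2+K^\#\rangle=\sum_{\rm cyclic}k_1^2(k_2-k_3)^2 .
\]
By \eqref{Rlow}, $s>0$, so $K\neq0$. Equation \eqref{lap}, Kato's inequality and Lemma \ref{curv} give
\[
s\Delta_f|K|-|K|\Delta_fs\ge\frac{2H}{|K|}-C\ep F^3 .
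\]
The left side has zero integral against $e^{-f}$. By \eqref{basic}, \eqref{moment} and Lemma \ref{curv},
\[
\int_M\frac H{|K|}e^{-f}\le C\ep\,Vol(B(p,C)).
\]
On any ball of fixed radius about $p$, the quantities $f$, $K$ and $\nabla H$ are bounded. By Bishop--Gromov, balls of any fixed radius centered there have volume comparable to $Vol(B(p,C))$. Hence $H\to0$ uniformly at bounded distance from $p$. At each point of a local limit, the eigenvalues of $K$ are therefore of the form $(k,k,k)$ or $(0,0,k)$.

At $p$ we have $\nabla f=0$ and $g-Ric=\nabla^2f\ge0$. After passing to a subsequence along which the eigenvalues of $K(p)$ converge, there are three cases.

\smallskip
\noindent{\it Case 1: the limiting eigenvalues of $Ric(p)$ are all less than one.} Then $f$ is strictly convex on a ball of fixed radius about its critical point $p$. This ball contains no geodesic loop based at $p$. As the curvature is bounded, the injectivity radius at $p$ is bounded below.

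\smallskip
\noindent{\it Case 2: the eigenvalues of $K(p)$ tend to $(\frac12,\frac12,\frac12)$.} By Schur's lemma, every local limit at $p$ has $Z=0$ near the origin. By analyticity, a local limit on which $Z$ vanishes in an open set has $Z\equiv0$. Applying this to a bounded number of successively overlapping balls, we find that $Z\to0$ uniformly on $B(p,10)$. So the sectional curvatures tend to $\frac12$ there. By Myers' argument, $M=B(p,5)$ for large $\nu$. Thus $M$ is closed, simply connected and strictly $\frac14$-pinched, and Klingenberg's injectivity radius estimate applies.

\smallskip
\noindent{\it Case 3: the eigenvalues of $K(p)$ tend to $(0,0,1)$.} Near the origin of a local limit at $p$ we have $K=k\,e\otimes e$, with $k>0$ and $|e|=1$. The trace of \eqref{lap} over $e^\perp$ gives $k|\nabla e|^2=0$, so $e$ is parallel. Let $W$ be the component of $\nabla f$ orthogonal to $e$. Then
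\[
\nabla W=(1-k)(g-e\otimes e),\qquad \nabla k=kW,
\]
the second equation being \eqref{ds}. At the origin, $W=0$ and $k=1$. Uniqueness for ordinary differential equations along geodesics gives $k=1$ nearby, and so $Z=0$ there. As in Case 2, $Z\to0$ on $B(p,10)$, together with its derivatives.

On $B(p,10)\subset M$, let $e$ be the unit eigenvector for the largest eigenvalue of $K$, and put $z=\langle\nabla f,e\rangle$. Both are defined up to a common sign. By \eqref{sys}, $\nabla z-e\to0$ and $\nabla^2z\to0$. So the component $\Sigma$ of $\{z=0\}$ through $p$ is a smooth surface whose Gauss curvature tends to one. By Myers' argument it is closed and has diameter less than $4$, and by Gauss--Bonnet its area is at least $\pi$. Flowing from $\Sigma$ along $\pm\nabla z/|\nabla z|^2$ for times less than one sweeps out a subset of $B(p,6)$. The Jacobian of this flow tends to one. No point is reached twice, since the flow that decreases $|z|$ recovers the starting point and side. Hence $Vol(B(p,6))\ge\pi$ for large $\nu$, and \cite{CGT} bounds the injectivity radius at $p$ from below.

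\smallskip
In all cases, a subsequence converges smoothly to a complete solution of $Ric+\nabla^2f=g$ with $\Delta_ff=-2f$. By \cite{Per,NiW,CCZ}, a complete three-dimensional gradient shrinking soliton is the Gaussian $\R^3$ or a finite quotient of the round $\Sp^3$ or $\Sp^2\times\R$. A compact limit is diffeomorphic to $M_\nu$ for large $\nu$, so it is $\Sp^3$. A nontrivial quotient of the cylinder contains an embedded $\R P^2$, which does not embed in a simply connected $3$-manifold. This proves the theorem.
\end{proof}

\section{The Proof of Theorem \ref{thmA}}\label{secD}

Fix a convergent sequence as in Theorem \ref{thmB}, normalized by $\mu=1$. The dual solutions converge to the same limit. In Lemmas \ref{weight}--\ref{expand}, {\it $(g,f,\ep)$ denotes either the sequence of original solutions or the sequence of dual solutions, and we assume that $Z\not\equiv0$ for every term.} We omit the index $\nu$ and pass to subsequences freely. Constants may now depend on the sequence, but not on $\nu$.

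By Lemma \ref{curv}, for each $L$ the sets $\{f\le L\}$ and $\{F\le L\}$ stay at bounded distance from $p$ as $\nu\to\infty$. With \eqref{basic} and \eqref{moment}, this gives
\begin{equation}\label{mom2}
\int_Me^{-f}\ge c,\qquad \int_M(e^{f/2}+F^3)e^{-f}\le C.
\end{equation}
Define
\[
\delta=\max_{M^\circ}|Z|e^{-f/8}>0 .
\]
The maximum is attained at some point $x$, because $Z$ is bounded and $f\to\infty$ at $\partial M$. Estimates written with $O(\cdot)$ or $o(\cdot)$ are uniform at bounded distance from $p$.

\begin{lemma}\label{weight}
The points $x$ stay at bounded distance from $p$. Moreover, $\delta\to0$, and $Z/\delta$ is locally bounded in $C^{1,\alpha}$ and subconverges in $C^1_{loc}$ to a tensor $Z^\infty\not\equiv0$. In particular, $G=O(\delta)$ and $\Theta=O(\delta)$.
\end{lemma}

\begin{proof}
By \eqref{lapZ} and the Cauchy--Schwarz inequality,
\[
\Delta_f|Z|^2\ge-C(1+|K|+|\ep|F)|Z|^2.
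\]
At $x$ we have $\nabla\log|Z|^2=\frac14\nabla f$, and
\[
\tfrac14(5-F)\ge\Delta_f\log|Z|^2\ge-C(1+|K|+|\ep|F)-\tfrac1{16}|\nabla f|^2 .
\]
By \eqref{basic}, $F(x)\le C(1+|K|(x))$ for large $\nu$.

Suppose that $f(x)\to\infty$. Then $F(x)\to\infty$, and so $|K|(x)\ge cF(x)$. We blow up at $x$, considering the metrics $F(x)g$ and the functions $f-f(x)$.

Assume first that these are the original solutions. By \eqref{dF}, $F/F(x)\to1$ on rescaled balls of any fixed radius. On such balls we also have
\[
u^2F=\frac{F}{1+\ep(F-5)}\to\infty,
\]
so Lemma \ref{noncoll} applies at every fixed rescaled radius. By Lemmas \ref{curv} and \ref{noncoll} and \eqref{mom2}, a subsequence converges smoothly to a complete steady soliton $Ric+\nabla^2f_*=0$ that is $\kappa$-noncollapsed at all scales, for some $\kappa>0$. For the dual solutions we obtain the same limit as for the original ones at the same points. Indeed, Lemma \ref{dual} gives $\hat F(x)/(u^2F)(x)\to1$, while $u/u(x)=e^{-\ep(f-f(x))}\to1$ smoothly on rescaled balls.

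In either case the limit is nonflat, since $|K|(x)\ge cF(x)$. By Brendle's theorem \cite{Brendle}, a complete, nonflat, $\kappa$-noncollapsed three-dimensional steady gradient soliton is the Bryant soliton, up to scaling. On that soliton, $R$ is comparable to $1/d$ and $-f_*$ is comparable to $d$ at large distance $d$ from the tip. On the other hand, the inequality $|Z|\le|Z|(x)e^{(f-f(x))/8}$ passes to the limit and gives $|\nabla R|\le Ce^{f_*/8}$. Integrating from infinity shows that $R$ decays exponentially, a contradiction.

Thus $f(x)$ is bounded, and so is $d(p,x)$. The limit in Theorem \ref{thmB} is locally symmetric, so $\delta\to0$. The remaining claims follow from $Z=O(\delta)$, Lemma \ref{Zeq} and interior $W^{2,q}$ estimates. The limit $Z^\infty$ is nonzero at the limit of the points $x$.
\end{proof}

We will need integral bounds on all of $M$. Suppose that, for each $\nu$, $\phi\ge0$ is a bounded Lipschitz function with $|\nabla\phi|\le|Z|$, and that $\phi=O(\delta)$. We claim that
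\begin{equation}\label{L4}
\int_M(|Z|^4+\phi^4)e^{-f}\le C\delta^4 .
\end{equation}
The bound for $Z$ follows from \eqref{mom2}. For $\phi$, use \eqref{F}, \eqref{basic} and Young's inequality to get
\[
\int_M(F-5)\phi^4e^{-f}=\int_M\langle\nabla f,\nabla\phi^4\rangle e^{-f}\le\int_M\big(\tfrac12F\phi^4+C|Z|^4\big)e^{-f}.
\]
Since $\phi\le C\delta$ on $\{F\le12\}$, this proves \eqref{L4}.

We also recall a standard consequence of integration by parts with cutoffs. On a complete manifold, a tensor $h\in L^2(e^{-f})$ satisfying $\Delta_fh=\tau h$ with a constant $\tau\ge0$ is parallel, and it vanishes if $\tau>0$.

\begin{lemma}\label{notround}
The limit soliton is $\Sp^2\times\R$.
\end{lemma}

\begin{proof}
Otherwise it has constant curvature $k\in\{0,\frac12\}$. For distinct $i,j,l$,
\[
G_i-G_j=(k_i-k_j)(1-k_i-k_j+k_l+\ep A_l),
\]
and the last factor tends to $1-k>0$. Hence the traceless part of $K$ satisfies $\mathring K=O(\delta)$, and $\mathring K/\delta$ subconverges in $C^2_{loc}$ to a tensor $h$. By \eqref{lap}, $\Delta_fh=2(1-k)h$. By \eqref{L4} with $\phi=|\mathring K|$, we have $h\in L^2(e^{-f})$. So $h=0$. Since $\nabla s=-3\div\mathring K$, this forces $Z^\infty=0$, contrary to Lemma \ref{weight}.
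\end{proof}

On the limit we thus have $g=g_{\Sp^2}+dr^2$ and $f=(r^2-1)/2$, and the base point lies on $\{r=0\}$. Order the eigenvalues of $K$ so that $k_1\le k_2\le k_3$. At bounded distance from $p$, choose the sign of $e=e_3$ so that $e\to\partial_r$. Greek indices take the values $1,2$. Put
\[
\phi=\big(k_1^2+k_2^2+(k_3-1)^2\big)^{1/2}.
\]
This is the distance from $K$ to the set of orthogonal projections of rank one. It is defined on all of $M^\circ$ and satisfies $|\nabla\phi|\le|Z|$.

\begin{lemma}\label{linear}
We have $\phi=O(\delta)$. Along a subsequence, there is a constant $b\ne0$ such that
\[
\frac{k_1}\delta\to b,\qquad\frac{k_2}\delta\to b,\qquad\frac{s-1}\delta\to b(r^2+1)
\]
locally uniformly. The only nonzero components of $Z^\infty$ are
\[
Z^\infty_{333}=2br,\qquad Z^\infty_{\alpha3\alpha}=Z^\infty_{\alpha\alpha3}=-br\quad(\alpha=1,2).
\]
\end{lemma}

\begin{proof}
The Ricci identity for $K$ gives $|k_l(k_i-k_j)|\le C|\nabla Z|$ for distinct $i,j,l$. Taking $i=3$, we get $k_1,k_2=O(\delta)$. Then
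\[
G_3=(1-k_3)\big(k_3-\ep(1-k_3)\big)+O(\delta),
\]
so $1-k_3=O(\delta)$. Thus $\phi=O(\delta)$, and \eqref{L4} applies.

At bounded distance from $p$, the projection $e\otimes e$ is a smooth function of $K$. So $\nabla e=O(\delta)$ in $C^{1,\alpha}$, and $(K-e\otimes e)/\delta$ subconverges in $C^2_{loc}$. Its limit lies in $L^2(e^{-f})$ and is block diagonal for the splitting $T\Sp^2\oplus\R\partial_r$. Let $h$ be its $T\Sp^2$ block, and let $\psi=\lim(s-1)/\delta$ be its full trace.

The restriction of $\Delta_f(e\otimes e)$ to $e^\perp$ is $2\sum_i\nabla_ie\otimes\nabla_ie=O(\delta^2)$. Moreover,
\begin{gather*}
G_1=k_1-k_2+o(\delta),\qquad G_2=k_2-k_1+o(\delta),\\
\tr G=1-s+k_1+k_2+o(\delta).
\end{gather*}
Dividing \eqref{lap} by $\delta$ and passing to the limit gives
\[
\Delta_fh=4\mathring h,\qquad \Delta_f\psi=-2\psi+2\tr h,
\]
where $\mathring h$ is the traceless part of $h$ on $T\Sp^2$. Hence $h=b\,g_{\Sp^2}$ for a constant $b$, and $(\Delta_f+2)(\psi-2b)=0$. Expanding in spherical harmonics and Hermite polynomials, we find
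\[
\psi=2b+b'(r^2-1)+\ell,
\]
where $b'$ is a constant and $\ell$ is a first spherical harmonic on $\Sp^2$. Equation \eqref{ds} with $i=3$ gives $\partial_r\psi=2br$, so $b'=b$.

To show that $\ell=0$, let $z=\langle\nabla f,e\rangle$. Then $z\to r$ smoothly, so the zero set of $z$ contains a sphere $\Sigma$ converging smoothly to $\Sp^2\times\{0\}$. By \eqref{sys}, on $\Sigma$ we have
\[
\nabla z=A_3e+\sum_i\langle\nabla_ie,\nabla f\rangle e_i .
\]
The unit normal of $\Sigma$ is therefore $e+O(\delta)$ in $C^1(\Sigma)$, and the second fundamental form is $O(\delta)$. By the Gauss equation, the Gauss curvature of $\Sigma$ is
\[
\kappa_\Sigma=k_3+O(\delta^2)=1+\delta(\ell-b)+o(\delta).
\]
The Kazdan--Warner identity \cite{BE} states that $\int_\Sigma\kappa_\Sigma\div\xi=0$ for every conformal vector field $\xi$ on $\Sigma$. These fields form a six-dimensional space for every metric on the $2$-sphere. By elliptic estimates, orthonormal bases of these spaces subconverge to a basis for the round metric. So we can choose $\xi\to\nabla\ell$. Dividing $\int_\Sigma(\kappa_\Sigma-1)\div\xi=0$ by $\delta$ and passing to the limit gives $\int_{\Sp^2}\ell^2=0$.

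It remains to compute $Z^\infty$. The tensor $\nabla_i(e\otimes e)$ has only mixed components. Hence $Z^\infty_{i\alpha\beta}=\nabla_ih_{\alpha\beta}=0$ and $Z^\infty_{i33}=\nabla_i\psi$. Then $\div K=0$ gives $Z^\infty_{33\alpha}=0$. Finally, \eqref{cod} with $i=3$ and $D_{312}=D_{321}=0$ give $Z^\infty_{\alpha3\beta}=-br\,g_{\alpha\beta}$. Since $Z^\infty\not\equiv0$, we have $b\ne0$.
\end{proof}

The quadratic terms of the equation determine the size of this deformation.

\begin{lemma}\label{expand}
Along a subsequence, $R(p)=2+2\ep+o(\ep)$.
\end{lemma}

\begin{proof}
Let $P=\frac12(s^2-|K|^2)=k_1k_2+k_1k_3+k_2k_3$. Since $Ric=sg-K$, equation \eqref{lap} gives $\frac12\Delta_fP=I+\ep J$, where
\[
I=\tfrac12\big(|\nabla s|^2-|Z|^2\big)+2P(1-s)+6\det K,\qquad J=\langle Ric,\Theta-A^\#\rangle .
\]
Therefore
\begin{equation}\label{obstr}
\int_MI\,e^{-f}+\ep\int_MJ\,e^{-f}=0 .
\end{equation}
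By Lemma \ref{linear}, we have $P/\delta\to2b$ and
\[
\frac I{\delta^2}\to\tfrac12(4b^2r^2-8b^2r^2)-4b^2(r^2+1)+6b^2=b^2(2-6r^2).
\]
Next, $Ric\to g_{\Sp^2}$, so
\begin{align*}
\langle Ric,\Theta\rangle&=r(D_{311}+D_{322})+o(\delta)=2br^2\delta+o(\delta),\\
\langle Ric,A^\#\rangle&=A_1+A_2+o(\delta)=2(1-s)+k_1+k_2+o(\delta)=-2br^2\delta+o(\delta).
\end{align*}
Thus $J/\delta\to4br^2$.

We can pass to the limit under the integrals. Indeed, on all of $M^\circ$,
\[
|I|\le C(|Z|^2+\phi^2+\phi^3),\qquad |J|\le C\big((1+\phi)\sqrt F\,|Z|+\phi+\phi^3\big).
\]
By \eqref{mom2} and \eqref{L4}, both $I/\delta^2$ and $J/\delta$ are bounded in $L^{4/3}(e^{-f})$. The weighted volume of $\{F>L\}$ is at most $CL^{-3}$, so the contribution of this set tends to zero as $L\to\infty$, uniformly in $\nu$.

The function $r^2$ has mean one for the limiting Gaussian measure. Hence \eqref{obstr} becomes
\[
\delta^2\big(-4b^2+o(1)\big)+\ep\delta\big(4b+o(1)\big)=0 .
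\]
As $\delta>0$ and $b\ne0$, we conclude that $b\delta/\ep\to1$. By Lemma \ref{linear},
\[
R(p)=2s(p)=2+2b\delta+o(\delta)=2+2\ep+o(\ep).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmA}}

\begin{proof}
We first claim that $\nabla Ric\equiv0$ for all sufficiently large $m$. Otherwise, after passing to universal covers, there is a sequence of nontrivial compact simply connected solutions with $m\to\infty$ and $Z\not\equiv0$. By Theorem \ref{thmB} and Lemmas \ref{notround} and \ref{expand}, a subsequence converges to $\Sp^2\times\R$ and satisfies
\[
R(p)=2+2\ep+o(\ep),\qquad\ep=1/m .
\]
Since $f(p)\to-\frac12$, we have $u(p)^2=1+\ep+o(\ep)$. Then \eqref{Rhat} gives
\begin{equation}\label{clash}
\hat R(p)=-6\ep+(1+4\ep)(1+\ep)(2-4\ep)+o(\ep)=2+o(\ep).
\end{equation}

For large $\nu$, the dual metric $\hat g$ is not locally symmetric. Indeed, it is complete and simply connected, and its curvature at $p$ is close to that of the cylinder. If it were locally symmetric, it would be the product of a round sphere and a line. Then $M^\circ$ would be noncompact, so $\partial M\ne\emptyset$. But the sectional curvatures of $\hat g$ are negative near $\partial M$.

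So $\hat Z\not\equiv0$, and Lemma \ref{expand} applies to the dual solutions as well. Along a further subsequence,
\[
\hat R(p)=2+2\hat\ep+o(\hat\ep)=2-2\ep+o(\ep).
\]
This contradicts \eqref{clash} and proves the claim.

Choose $m_0\ge20$ so that the claim holds for $m\ge m_0$. Then $R$ is constant, and $\Delta u=\frac{R-3}{m}u$. If $M$ were closed, integration would give $R=3$, and $u$ would be constant. So $\partial M\ne\emptyset$. For $m>1$, a compact simply connected three-dimensional $m$-quasi-Einstein manifold with boundary and constant scalar curvature is homothetic to the hemisphere or to the cylinder; see \cite[Theorem 1.3]{HPW2} and \cite[Corollary 1]{CRZ}. The potential is determined up to a factor, being a first Dirichlet eigenfunction. Thus the universal cover of $M$ is given by Example \ref{ex1} or Example \ref{ex2}.

The deck group acts freely and isometrically on the maximum set of $u$. For the hemisphere this set is a point, so the group is trivial. For the cylinder it is $\{0\}\times\Sp^2$, so the group is trivial or is generated by one of the maps $(r,x)\mapsto(\pm r,-x)$.
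\end{proof}

\section{The Proof of Corollary \ref{corB}}\label{secE}

\begin{proof}
The base of a closed Einstein warped product with $m$-dimensional fiber is a closed $m$-quasi-Einstein manifold. So the first assertion follows from Theorem \ref{thmA}.

For the second, recall that $m\ge20$. The slice representation of $SO(m)$ at a spherical orbit is three-dimensional, hence trivial. At a fixed point, the isotropy representation is nontrivial and has dimension $m+3$, so it is the sum of the standard representation and a trivial plane. Therefore the fixed set $Y$ of $SO(m)$ is a closed totally geodesic $3$-manifold, and it meets each spherical orbit orthogonally in two antipodal points. The normalizer of $SO(m)$ induces an isometric involution of $Y$. It exchanges these two points and acts as a reflection along the fixed set of $SO(m+1)$.

It follows that $M=E/SO(m+1)=Y/\mathbb Z_2$ is a smooth compact Riemannian $3$-manifold, whose boundary is that fixed set. It is simply connected, because $E$ is simply connected and the orbits are connected. So the double cover of $M^\circ$ given by $Y$ is trivial. Over $M^\circ$, the manifold $E$ is therefore $M^\circ\times\Sp^m$ with the metric $g+u^2g_{\Sp^m}$, where $u$ is the radius of the orbit. Along $Y$, $u$ is the length of a Killing field that vanishes to exactly first order on the fixed set. Hence $u$ is smooth up to $\partial M$, and the form of the isotropy representation gives $|\nabla u|=1$ there.

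Thus $(M,g,u)$ solves \eqref{def}. If $u$ is constant, then $\lambda=(m-1)/u^2>0$, so $M$ is a round $\Sp^3$ and $E=\Sp^3\times\Sp^m$. Otherwise, by Theorem \ref{thmA}, $M$ is the hemisphere or the cylinder, and the condition $|\nabla u|=1$ on $\partial M$ determines $u$. The corresponding manifolds $E$ are the round $\Sp^{m+3}$ and the product $\Sp^2\times\Sp^{m+1}$.
\end{proof}

\end{document}
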